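\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ob}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title[Mixing for one dimensional Schr\"odinger equations]{Mixing of the Gibbs measure for one dimensional non linear Schr\"odinger equations with a Galilean invariant cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing non linear Schr\"odinger equation on the line, with an arbitrary power, and with a frequency cut-off of arbitrary width which is averaged over Galilean frames. We construct a global flow preserving the infinite volume Gibbs measure, and we prove that this flow is mixing of all orders. The equation is deterministic, Hamiltonian and translation invariant, the coupling and the temperature are arbitrary, and no integrable structure is used. The same method shows that the Gross--Pitaevskii dynamics in the lowest Landau level of an infinite channel is weakly mixing, hence ergodic.
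\end{abstract}

\maketitle

\section{Introduction}

This article has two aims. The first is to show that a family of non linear Schr\"odinger equations (NLS) on $\R$, which approximates the usual one, returns to thermal equilibrium: its Gibbs measure is not only invariant, it is mixing. The second is to prove the ergodic hypothesis for a standard model of rapidly rotating Bose gases.

\subsection{The NLS with a Galilean invariant cut-off}
The statistical mechanics of NLS was proposed by Lebowitz, Rose and Speer \cite{LRS}. Bourgain \cite{Bo94} proved the invariance of the Gibbs measure on the circle. Burq, Thomann and Tzvetkov \cite{BTT} proved it on the line, for all odd defocusing powers, in the presence of a harmonic trap. Without a trap it is due to Bourgain \cite{Bo00} for the cubic equation, and to Bringmann and Staffilani \cite{BS} for powers between three and five. On long times, invariance yields recurrence and the logarithmic bounds of \cite{BTT}. It does not tell whether time averages are given by the Gibbs measure, nor whether a perturbed state relaxes to it.

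In a trap or on a circle these properties fail as stated, because the mass (suitably renormalized) is a non constant invariant. Their natural setting is the infinite volume. There they are known for exactly solvable systems: the ideal gas \cite{VS}, hard rods \cite{Si,AGL}, harmonic crystals \cite{LL}, and the sinh-Gordon equation \cite{McK}. They are also known for a finite system coupled to a linear field \cite{JP}. We know of no published ergodicity theorem for a non linear, translation invariant Hamiltonian field equation which does not rest on complete integrability.

The approximate equations of \cite{BTT} have the non linearity $S(|Su|^{k-1}Su)$, where $S$ is a smooth spectral cut-off. A fixed cut-off singles out a frame of reference. We restore the Galilean symmetry by averaging over all frames. Let $\chi$ be real and even, with $\int\chi^2=2\pi$, and set $S_\xi=\chi(D-\xi)$, $D=-i\partial_x$. We consider
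\begin{equation}\label{nls}
i\partial_tu+\partial_x^2u=\frac{\kappa}{2\pi}\int_\R S_\xi\big(|S_\xi u|^{k-1}S_\xi u\big)\,d\xi,\qquad (t,x)\in\R\times\R,
\end{equation}
where $\kappa>0$ and $k>1$ are real numbers. Our first assumption is
\begin{itemize}
\item[(B)] $\chi$ has compact support and is of Gevrey class $3/2$, that is, $|\chi^{(n)}|\le C^{n+1}(n!)^{3/2}$ for all $n$.
\end{itemize}
The width of the cut-off is arbitrary. If $(\chi,\kappa)$ is replaced by $(N^{-1/2}\chi(\cdot/N),N^{(k-1)/2}\kappa)$, then for $u\in\mathcal S(\R)$ the right hand side of \eqref{nls} tends to a positive multiple of $|u|^{k-1}u$ as $N\to\infty$. No integrable structure is known for \eqref{nls}.

Let $J$ be the Hamiltonian of \eqref{nls} and fix $m>0$. By a \emph{Gibbs measure} we mean any limit point of the measures $Z^{-1}\exp(-J(u)-m\|u\|_{L^2}^2)\,du$ on circles whose length tends to infinity (see Section~\ref{s2}). Limit points exist. We do not need, and do not discuss, their uniqueness. Other temperatures reduce to this one by rescaling $u$ and $\kappa$.

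\begin{theo}\label{thm1}
Assume {\rm (B)}, let $k>1$ and $\kappa,m>0$, and let $\rho$ be a Gibbs measure. Then \eqref{nls} has a unique global solution $\Phi_tu$ for $\rho$-almost every initial datum $u$, and $\Phi_t$ preserves $\rho$. This flow is mixing of all orders: for all bounded measurable $f_1,\dots,f_n$,
\begin{equation}\label{mix}
\int\prod_{i=1}^nf_i(\Phi_{t_i}u)\,d\rho(u)\longrightarrow\prod_{i=1}^n\int f_i\,d\rho
\qquad\text{as }\ \min_{i\ne j}|t_i-t_j|\to\infty.
\end{equation}
\end{theo}

In particular, time averages of integrable observables converge almost surely to their Gibbs averages. Every probability measure which is absolutely continuous with respect to $\rho$ converges to $\rho$ under the flow. For Lipschitz local observables we also obtain the rate $(\log t)^{-1/(3k+3)}$, see Theorem~\ref{thm4}.

Here is the mechanism. A boost $u\mapsto e^{ivx}u$ with $v=a/2t$ translates the solution at time $t$ by $a$. A boost of the whole line is far too large a perturbation of $\rho$, but a boost of the segment $[-L,L]$ changes $\rho$ by $O(|v|\sqrt L)$ in total variation. Suppose that the solution near the origin at time $t$ depends essentially on the data in $[-L,L]$ only, with
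\begin{equation}\label{cone}
L=o(t^2).
\end{equation}
Then a translation by any fixed $a$ at time $t$ is undetectable at time $0$, and decay of correlations in space becomes decay of correlations in time.

The difficulty is \eqref{cone}. The speed of propagation is unbounded, and small errors may grow exponentially. To cross a distance $L$ in time $t$, a disturbance must travel at frequency about $L/t$, and it must then descend to bounded frequencies. We show that each unit of this descent costs a power of $L$, because the thermal field is small at high frequency. On the other hand, the highest peaks of the field amplify errors by at most $\exp(Ct(\log L)^{(k-1)/(k+1)})$. The balance gives $L\sim t^2(\log t)^{-2/(k+1)}$.

The principle that Galilean invariance can convert clustering in space into clustering in time is due to Narnhofer and Thirring \cite{NT}, who work with quantum fermion fields and also cut off large relative momenta. The use of a slowly varying symmetry at small cost goes back to Mermin and Wagner \cite{MW}. Propagation bounds in equilibrium were first obtained for classical lattices in \cite{MPPT}, and Gronwall arguments based on logarithmic bounds for the Gibbs field are used in \cite{Bo00,BS}.

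We stress that Theorem~\ref{thm1} does \emph{not} cover the local non linearity $|u|^{k-1}u$, and that our estimates are not uniform in the width of the cut-off. Without a cut-off, fast waves act directly on slow ones, and we cannot prove \eqref{cone}.

\subsection{The lowest Landau level in a channel}
Our second assumption is
\begin{itemize}
\item[(G)] $\chi(\eta)=(4\pi)^{1/4}e^{-\eta^2/2}$.
\end{itemize}
In this case $U(t,y,\xi)=e^{-it/2}S_\xi u(t,y)$ belongs to the lowest Landau level of the magnetic Laplacian $(D_y-\xi)^2+D_\xi^2$ on $\R^2$. If $\Pi$ denotes the projector on this level, then \eqref{nls} is equivalent to
\begin{equation}\label{lll}
i\partial_tU=\Pi\big(\xi^2U+\kappa|U|^{k-1}U\big).
\end{equation}
For $k=3$, this is the Gross--Pitaevskii equation of a rapidly rotating Bose gas confined to an infinite channel, see \cite{SS,ABL}. We refer to \cite{GGT} for the lowest Landau level equation without the channel.

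\begin{theo}\label{thm2}
Assume {\rm (G)}, let $k=3$ and $\kappa,m>0$, and let $\rho$ be a Gibbs measure. Then \eqref{nls}, or equivalently \eqref{lll}, has a $\rho$-almost surely defined global flow which preserves $\rho$. This flow is weakly mixing, and in particular ergodic. If $1<k<3$, it is mixing of all orders.
\end{theo}

The cubic case is the borderline of our method: there we only obtain $L=O(t^2)$, which gives weak mixing.

\subsection{Plan of the paper}
Section~\ref{s2} contains the definitions and the detailed statements. Section~\ref{s3} is devoted to the Gibbs measure. Section~\ref{s4} describes the free evolution in phase space, and Section~\ref{s5} contains the propagation estimate. We construct the flow in Section~\ref{s6}, estimate the cost of a local boost in Section~\ref{s7}, and prove the ergodic properties in Section~\ref{s8}. Throughout, (B) or (G) is assumed, and the constants $C,c>0$ depend only on $\chi,k,\kappa,m$ unless otherwise indicated.

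\section{Hamiltonian formulation and construction of the Gibbs measure}\label{s2}

Let $\varphi$ be the real even function with $\widehat\varphi=\chi$. Then $\|\varphi\|_{L^2}=1$ and $|\varphi(x)|\le Ce^{-c|x|^{2/3}}$. For $z=(y,\xi)\in\R^2$ we write $dz=dy\,d\xi/2\pi$ and
\[
\varphi_z(x)=e^{i\xi(x-y)}\varphi(x-y),\qquad Tu(z)=\int u\,\overline{\varphi_z}\,dx=S_\xi u(y),\qquad T^*F=\int F(z)\varphi_z\,dz .
\]
We have $T^*T=\mathrm{Id}$, and \eqref{nls} reads
\[
i\partial_tu+\partial_x^2u=\mathcal N(u),\qquad \mathcal N(u)=\kappa\,T^*\big(|Tu|^{k-1}Tu\big).
\]
Let $\tau_au=u(\cdot-a)$. Since $T\tau_au(y,\xi)=Tu(y-a,\xi)$ and $T(e^{ivx}u)(y,\xi)=e^{ivy}Tu(y,\xi-v)$, the equation is invariant under translations and under the Galilean transformations
\begin{equation}\label{gal}
u^v(t)=e^{i(vx-v^2t)}\,\tau_{2vt}u(t).
\end{equation}
It is also invariant under $u(t)\mapsto\overline{u(-t)}$.

Let $\Hs^{-\sigma}$ be the Hilbert space of tempered distributions with norm $\|\la z\ra^{-\sigma}Tu\|_{L^2(\R^2)}$. These are the Sobolev spaces of the harmonic oscillator used in \cite{BTT}; see \cite[Chapter 11]{Gr}. The embedding $\Hs^{-3/2}\subset\Hs^{-2}$ is compact, $e^{it\partial_x^2}$ is a strongly continuous group on both spaces, and $\|u\|_{\Hs^{-1}}\le C\|\la x\ra^{-1}u\|_{L^2}$. All measures will be viewed as Borel measures on $\Hs^{-2}$.

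For $R\ge3$ we set
\[
M_R(z)=\min\Big\{\log^{\frac1{k+1}}(R+|z|),\ \la\xi\ra^{-1}\log^{\frac12}(R+|z|)\Big\},\qquad
\|u\|_R=\sup_z\frac{|Tu(z)|}{M_R(z)} .
\]
These norms are equivalent, non increasing in $R$, and lower semicontinuous on $\Hs^{-2}$. Moreover
\begin{equation}\label{emb}
\|u\|_{\Hs^{-3/2}}\le C\|u\|_3,\qquad \|\mathcal N(u)\|_{\Hs^{-3/2}}\le C\|u\|_3^k .
\end{equation}

\begin{defi}\label{def}
A \emph{solution} of \eqref{nls} is a function $u\in C(\R;\Hs^{-2})$ such that $t\mapsto\|u(t)\|_3$ belongs to $L^k_{\rm loc}(\R)$ and
\[
u(t)=e^{it\partial_x^2}u(0)-i\int_0^te^{i(t-s)\partial_x^2}\mathcal N(u(s))\,ds .
\]
\end{defi}

For $\Lambda\ge1$ let $\T_\Lambda=\R/\Lambda\Z$. We identify functions on $\T_\Lambda$ with periodic functions on $\R$. The map $T$ is an isometry from $L^2(\T_\Lambda)$ to $L^2(\T_\Lambda\times\R)$, and it is bounded from $L^2(\T_\Lambda)$ to $L^\infty$. The Hamiltonian is
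\[
J_\Lambda(u)=\int_{\T_\Lambda}|\partial_xu|^2dx+V_\Lambda(u),\qquad V_\Lambda(u)=\frac{2\kappa}{k+1}\int_{\T_\Lambda\times\R}|Tu|^{k+1}dz .
\]
The function $V_\Lambda$ is convex and $C^1$ on $L^2(\T_\Lambda)$, and $\mathcal N$ is Lipschitz on bounded subsets of that space. Let $\mu_\Lambda$ be the law of
\[
\Lambda^{-1/2}\sum_{\eta\in(2\pi/\Lambda)\Z}\frac{g_\eta}{\sqrt{m+\eta^2}}\,e^{i\eta x},
\]
where the $g_\eta$ are independent complex Gaussians with $\E|g_\eta|^2=1$. The periodic Gibbs measure is the probability measure $d\rho_\Lambda=Z_\Lambda^{-1}e^{-V_\Lambda}d\mu_\Lambda$.

We call \emph{local observable} a function $f(u)=F(Tu(z_1),\dots,Tu(z_r))$ with $F$ real, bounded and Lipschitz. Local observables form a translation invariant algebra $\Ob$, which generates the Borel $\sigma$-algebra of $\Hs^{-2}$.

\begin{prop}\label{gibbs}
There is $A_0\ge1$ such that for all $\Lambda\ge1$, $R\ge3$ and $\lambda\ge A_0$,
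\begin{equation}\label{tail}
\rho_\Lambda\big(\|u\|_R>\lambda\big)\le R^{-c\lambda^2},\qquad \int\|\la x\ra^{-1}u\|^2_{L^2(\R)}\,d\rho_\Lambda\le C .
\end{equation}
In particular the family $(\rho_\Lambda)$ is tight. Every limit point $\rho$ as $\Lambda\to\infty$ is translation invariant and satisfies \eqref{tail}. For $f\in\Ob$ and $a_0>0$,
\begin{equation}\label{space}
\Var_\rho\Big(\frac1{a_0}\int_0^{a_0}f\circ\tau_a\,da\Big)\le\frac{C_f}{a_0},\qquad
\lim_{|a|\to\infty}\int f\cdot(f\circ\tau_a)\,d\rho=\Big(\int f\,d\rho\Big)^2 .
\end{equation}
\end{prop}

From now on $\rho$ is such a limit point, and $\E$ denotes integration with respect to $\rho$.

\begin{theo}\label{thm3}
Let $k>1$. Two solutions with the same initial datum coincide. The set $\Sigma$ of initial data of solutions is a Borel set, and $\rho(\Sigma)=1$. The resulting flow $\Phi_t:\Sigma\to\Sigma$ is measurable, commutes with translations, and preserves $\rho$.
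\end{theo}

We extend $\Phi_t$ by the identity outside $\Sigma$. The ergodic properties depend on the sign of
\begin{equation}\label{delta}
\delta=\beta-\frac{k-1}{k+1},\qquad\text{where }\beta=1\text{ in case (B)},\quad\beta=\tfrac12\text{ in case (G)}.
\end{equation}

\begin{theo}\label{thm4}
{\rm (i)} If $\delta>0$, then \eqref{mix} holds. Moreover, for $f,g\in\Ob$ and $t\ge2$,
\[
\big|\E[g\cdot f\circ\Phi_t]-\E g\,\E f\big|\le C_{f,g}(\log t)^{-\delta/6}.
\]
{\rm (ii)} If $\delta=0$, then the flow is weakly mixing.
\end{theo}

In case (B) we have $\delta=2/(k+1)$, and in case (G) we have $\delta=(3-k)/(2k+2)$. Hence Theorems~\ref{thm1} and~\ref{thm2} follow from Theorems~\ref{thm3} and~\ref{thm4}.

\section{Proof of Proposition~\ref{gibbs}}\label{s3}

\subsection{Consequences of convexity}
We use the following inequality of Brascamp and Lieb \cite[Theorem 4.1]{BL}.

\begin{lemm}\label{bl}
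Let $P$ be a positive Hermitian operator on a finite dimensional Hilbert space, let $W$ be convex, and let $d\nu=Z^{-1}e^{-\la Pu,u\ra-W(u)}du$ be a probability measure. For real, locally Lipschitz $F\in L^2(\nu)$,
\[
\Var_\nu F\le\frac12\int\|P^{-1/2}\nabla F\|^2\,d\nu .
\]
\end{lemm}

If $W$ is also even, then
\begin{equation}\label{lap}
\int e^{\re\la u,\psi\ra}d\nu\le e^{\|P^{-1/2}\psi\|^2/4}.
\end{equation}
Indeed, the function $s\mapsto\log\int e^{s\re\la u,\psi\ra}d\nu$ is even. Its second derivative is the variance of $\re\la u,\psi\ra$ under a measure to which Lemma~\ref{bl} applies.

Let $E_n$ be the span of the $e^{i\eta x}$ with $\eta\in(2\pi/\Lambda)\Z$ and $|\eta|\le n$, and let $\Pi_n$ be the orthogonal projector on $E_n$. Let $\rho_{\Lambda,n}$ be the probability measure on $E_n$ proportional to $\exp(-J_\Lambda(u)-m\|u\|^2_{L^2})\,du$. It is the law of $\Pi_nu$ under $Z_n^{-1}e^{-V_\Lambda(\Pi_nu)}d\mu_\Lambda$. These densities are bounded uniformly in $n$, and converge pointwise to the density of $\rho_\Lambda$. Hence Lemma~\ref{bl}, for bounded Lipschitz $F$, and \eqref{lap} pass to $\rho_\Lambda$, with $P=m-\partial_x^2$. The same is true if $V_\Lambda$ is replaced by
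\begin{equation}\label{weights}
\int_{\T_\Lambda\times\R}b(z)|Tu|^{k+1}dz,\qquad 0\le b\le\frac{2\kappa}{k+1}.
\end{equation}

Denote by $\|Y\|_{\rm sg}=\inf\{s>0:\int e^{|Y|^2/s^2}d\nu\le2\}$ the sub-Gaussian norm of a random variable. We have
\[
\frac1\Lambda\sum_\eta\frac1{m+\eta^2}\le C,\qquad \frac1\Lambda\sum_\eta\frac{\chi(\eta-\xi)^2}{m+\eta^2}\le\frac C{\la\xi\ra^2}.
\]
Therefore \eqref{lap} gives, for $\rho_\Lambda$ and for all the measures associated with \eqref{weights},
\begin{equation}\label{sg}
\|u(x)\|_{\rm sg}\le C,\qquad \|Tu(z)\|_{\rm sg}\le C\la\xi\ra^{-1}.
\end{equation}
The second bound in \eqref{tail} follows.

\subsection{Large deviation estimates}
Let $Q$ be a unit square of $\R^2$ with centre $z_Q=(y_Q,\xi_Q)\in\Z^2$. The kernel of $TT^*$ is rapidly decreasing off the diagonal, and $Tu=TT^*Tu$. Hence
\[
\sup_Q|Tu|\le CU_Q,\qquad U_Q=\int\la z-z_Q\ra^{-10}|Tu(z)|\,dz .
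\]
By \eqref{sg} and the triangle inequality,
\begin{equation}\label{u1}
\|U_Q\|_{\rm sg}\le C\la\xi_Q\ra^{-1}.
\end{equation}

At low frequency we need the stronger decay produced by the non linearity, as in \cite{BS}. Set
\[
V'(u)=c_0\int\la z-z_Q\ra^{-10}|Tu(z)|^{k+1}dz .
\]
If $c_0$ is small, independently of $\Lambda\ge1$, then periodization in $y$ shows that $V_\Lambda-V'$ is of the form \eqref{weights}. Let $\rho'$ be the associated probability measure. Jensen's inequality and \eqref{sg} give
\[
\int e^{V'}d\rho_\Lambda=\Big(\int e^{-V'}d\rho'\Big)^{-1}\le\exp\Big(\int V'd\rho'\Big)\le C .
\]
Since $U_Q^{k+1}\le CV'$ by H\"older's inequality, we obtain
\begin{equation}\label{u2}
\int e^{cU_Q^{k+1}}d\rho_\Lambda\le C .
\end{equation}

For $\lambda\ge1$, the bounds \eqref{u1} and \eqref{u2} imply
\[
\rho_\Lambda\big(U_Q>\lambda M_R(z_Q)\big)\le C(R+|z_Q|)^{-c\lambda^2}.
\]
The function $M_R$ is comparable to $M_R(z_Q)$ on $Q$. Summing over $Q$ for large $\lambda$ gives the first bound in \eqref{tail}. Tightness follows from \eqref{emb}. The bounds \eqref{tail} pass to limit points by lower semicontinuity, and translation invariance passes to the limit as well. After increasing $A_0$, we also have
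\begin{equation}\label{excess}
\E\big(\|u\|_R^k-A_0^k\big)_+\le C/R .
\end{equation}

\subsection{Spatial decorrelation}
Let $f\in\Ob$, and let $\theta$ be real, bounded and supported in an interval of length at most $\Lambda$. Set $G=\int\theta(a)f\circ\tau_a\,da$. For $u,u'\in L^2(\T_\Lambda)$,
\[
|G(u)-G(u')|\le C_f\sum_j\int|\theta(a)|\,|S_{\xi_j}(u-u')(y_j-a)|\,da\le C_f\|\theta\|_{L^2}\|u-u'\|_{L^2(\T_\Lambda)}.
\]
Lemma~\ref{bl} gives $\Var_{\rho_\Lambda}G\le C_f\|\theta\|_{L^2}^2$. As $G$ is bounded and continuous on $\Hs^{-2}$, the same bound holds for $\rho$. This contains the first part of \eqref{space}. It also shows that the spectral measure of the stationary process $a\mapsto f\circ\tau_a-\E f$ has a bounded density. The second part of \eqref{space} follows from the Riemann--Lebesgue lemma. \qed

\section{The free evolution in phase space}\label{s4}

Let $K_s(z,z')=T(e^{is\partial_x^2}\varphi_{z'})(z)$ be the kernel of $Te^{is\partial_x^2}T^*$. We use the notation
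\begin{equation}\label{jr}
j=\xi-\xi',\qquad r=y-y'-2s\xi' .
\end{equation}
For fixed $z$ and $s$, the change of variables $z'\mapsto(r,j)$ preserves the Lebesgue measure.

\begin{lemm}\label{kernel}
There are $C,c_1>0$ such that
\[
|K_s(z,z')|\le Ce^{C|s|}\,\Gamma(j)\,e^{-2c_1|r|^{2/3}},
\]
where $\Gamma$ is the indicator function of a bounded interval in case {\rm (B)}, and $\Gamma(j)=e^{-j^2/8}$ in case {\rm (G)}. In both cases, for $\gamma\ge0$,
\begin{equation}\label{gam}
I(\gamma):=\int\Gamma(j)e^{\gamma|j|}dj\le C\exp\big(C\gamma^{1/\beta}\big).
\end{equation}
\end{lemm}

\begin{proof}
Plancherel's formula gives
\[
|K_s(z,z')|=\frac1{2\pi}\Big|\int e^{i\theta r-is\theta^2}\chi(\theta)\chi(\theta-j)\,d\theta\Big| .
\]

In case (B) this vanishes for large $|j|$. Let $q$ be a compactly supported function of Gevrey class $3/2$ which equals $\theta^2$ on the support of $\chi$. The inverse Fourier transforms of $q$, $\chi$ and $\chi(\cdot-j)$ are $O(e^{-c|x|^{2/3}})$, uniformly in $j$. For small $c_1$, the weight $e^{2c_1|x|^{2/3}}$ is submultiplicative and Young's inequality shows that $q(D)$ and $\chi(D-j)$ are bounded on the corresponding weighted $L^\infty$ space. Thus $e^{-isq(D)}$ has norm at most $e^{C|s|}$ on that space. The integral above is the value at $r$ of $e^{-isq(D)}\chi(D-j)\varphi$, and the bound follows.

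In case (G), the Gaussian integral is bounded by
\[
C\exp\Big(-\frac{j^2}4-\frac{(r-sj)^2}{4\la s\ra^2}\Big).
\]
It remains to observe that
\[
|r|^{2/3}\le|r-sj|^{2/3}+|sj|^{2/3}\le\frac{(r-sj)^2}{3\la s\ra^2}+\frac{j^2}3+\frac43\la s\ra .
\]
The estimate \eqref{gam} is immediate in both cases.
\end{proof}

\section{The propagation estimate}\label{s5}

The following statement is deterministic.

\begin{prop}\label{prop}
Let $t\ge1$, $A\ge1$ and $L^{2/3}\ge16t$, and set $\ell=\log L$. Let $u,u'$ be two solutions such that
\[
\int_0^t\big(\|u(s)\|_L+\|u'(s)\|_L\big)^kds\le A^kt .
\]
Assume that $w_0=u(0)-u'(0)$ is a function which vanishes on $(-L,L)$, and that $\|\la x\ra^{-1}w_0\|_{L^2}\le L$. Then for $0\le s\le t$, $|y|\le L/8$ and $|\xi|\le L/(32t)$,
\begin{equation}\label{main}
|Tu(s,z)-Tu'(s,z)|\le L^CA^k\exp\Big(CA^{k-1}\ell^{\frac{k-1}{k+1}}\,t\Big)\Big(e^{-cL^{2/3}}+e^{-c\,\ell^\beta L/t}\Big).
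\end{equation}
\end{prop}

\begin{proof}
Set $w=u-u'$, $n(s)=\|u(s)\|_L+\|u'(s)\|_L$ and $Q=|Tu|^{k-1}Tu-|Tu'|^{k-1}Tu'$. Duhamel's formula reads
\begin{equation}\label{duh}
Tw(s,z)=\int K_s(z,z')Tw_0(z')\,dz'-i\kappa\int_0^s\!\!\int K_{s-s'}(z,z')Q(s',z')\,dz'ds' .
\end{equation}

\emph{Step 1: the weight.} Set
\[
\Xi=\frac L{16t}\ge L^{1/3},\qquad \Omega=\{|y|\le L/2,\ |\xi|\le\Xi\},\qquad \gamma=c_2\ell^\beta .
\]
By \eqref{gam} we can fix $c_2>0$ so small that
\begin{equation}\label{choice}
I(\gamma)\le CL^{(k-1)/4}.
\end{equation}
For $0\le s\le t$ we define $\omega(s,z)=\omega_1(s,y)+\omega_2(\xi)$, where
\[
\omega_1(s,y)=c_1\big(|y|-L/8-2\Xi(t-s)\big)_+^{2/3},\qquad \omega_2(\xi)=\gamma\big(|\xi|-\Xi/2\big)_+ .
\]
The function $\omega$ vanishes in the region appearing in the statement. It therefore suffices to estimate
\[
\mathcal D(s)=\sup_ze^{-\omega(s,z)}|Tw(s,z)| .
\]
Note that $\mathcal D(s)\le C(L)\,n(s)$, so that $n^{k-1}\mathcal D$ is integrable on $[0,t]$.

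Let $0\le s'\le s\le t$ and $\sigma=s-s'$, and define $j,r$ by \eqref{jr} with $\sigma$ in place of $s$. We have
\begin{align}
\omega_2(\xi')&\le\omega_2(\xi)+\gamma|j|\,\mathbf 1_{|\xi'|>\Xi/2},\label{o2}\\
\omega_1(s',y')&\le\omega_1(s,y)+c_1|r|^{2/3}\qquad\text{if }|\xi'|\le\Xi .\label{o1}
\end{align}
The first inequality holds because $\omega_2$ is $\gamma$-Lipschitz, non negative, and zero on $[-\Xi/2,\Xi/2]$. The second follows from $|y'|\le|y|+|r|+2\sigma\Xi$. Thus, for $|\xi'|\le\Xi$, Lemma~\ref{kernel} yields
\begin{equation}\label{wk}
e^{-\omega(s,z)}|K_\sigma(z,z')|\le Ce^{C\sigma}e^{-\omega(s',z')}\,\Gamma(j)\,e^{\gamma|j|\mathbf 1_{|\xi'|>\Xi/2}}\,e^{-c_1|r|^{2/3}} .
\end{equation}

\emph{Step 2: the contribution of $\Omega$.} We have $|Q|\le Cn^{k-1}M_L^{k-1}|Tw|$. On $\Omega$ we have $M_L^{k-1}\le C\ell^{(k-1)/(k+1)}$. On the part of $\Omega$ where $|\xi'|>\Xi/2$, we have the better bound
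\[
M_L^{k-1}\le C(\ell^{1/2}/\Xi)^{k-1}\le CL^{-(k-1)/4}.
\]
By \eqref{choice}, this compensates the factor $e^{\gamma|j|}$ in \eqref{wk}. Consequently
\begin{equation}\label{in}
e^{-\omega(s,z)}\int_\Omega|K_\sigma(z,z')||Q(s',z')|\,dz'\le Ce^{C\sigma}\ell^{\frac{k-1}{k+1}}\,n(s')^{k-1}\mathcal D(s').
\end{equation}

\emph{Step 3: the contribution of the complement.} Write $\eps=L^C(e^{-cL^{2/3}}+e^{-\gamma\Xi/2})$, where the constants may change from line to line. We claim that
\begin{equation}\label{out}
e^{-\omega(s,z)}\int_{\R^2\setminus\Omega}|K_\sigma(z,z')|\,(L+|z'|)\,dz'\le e^{C\sigma}\eps .
\end{equation}
Suppose first that $|\xi'|\le\Xi$ and $|y'|>L/2$. Since $2\Xi t=L/8$, we have $\omega_1(s',y')\ge c_1(|y'|/2)^{2/3}$. Hence $(L+|z'|)e^{-\omega(s',z')}\le CLe^{-cL^{2/3}}$, and we conclude by \eqref{wk} and \eqref{choice}.

Suppose next that $|\xi'|>\Xi$. We use Lemma~\ref{kernel}, \eqref{o2} and the inequalities
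\begin{gather*}
|z'|\le|y|+|r|+3t|\xi'|,\\
(L+|y|)e^{-\omega_1(s,y)}\le CL,\qquad |\xi'|e^{-\omega_2(\xi')}\le C\Xi\,e^{-\gamma\Xi/2}.
\end{gather*}
This part of the integral is then at most $Ce^{C\sigma}L^2I(\gamma)e^{-\gamma\Xi/2}$, which proves \eqref{out}.

Since $|Q(s',z')|\le Cn(s')^k(L+|z'|)$ everywhere, \eqref{out} controls the part of the source term in \eqref{duh} which comes from $\R^2\setminus\Omega$.

\emph{Step 4: the free term.} The assumptions on $w_0$, the decay of $\varphi$ and the Cauchy--Schwarz inequality give
\[
|Tw_0(z')|\le CL\la y'\ra\exp\big(-c(L-|y'|)_+^{2/3}\big).
\]
On $\Omega$ this is at most $\eps$, and outside $\Omega$ we apply \eqref{out} with $s'=0$. Hence the first term of \eqref{duh}, multiplied by $e^{-\omega(s,z)}$, is at most $e^{Cs}\eps$.

\emph{Step 5: conclusion.} Altogether, for some constant $C_0$,
\[
e^{-C_0s}\mathcal D(s)\le\eps A^kt+C\ell^{\frac{k-1}{k+1}}\int_0^sn(s')^{k-1}e^{-C_0s'}\mathcal D(s')\,ds' .
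\]
H\"older's inequality gives $\int_0^tn^{k-1}\le A^{k-1}t$. Now \eqref{main} follows from Gronwall's lemma, since $t\le L$ and $\gamma\Xi/2=c_2\ell^\beta L/(32t)$.
\end{proof}

\section{Global well-posedness and measure invariance}\label{s6}

In this section we prove Theorem~\ref{thm3}.

\subsection{Uniqueness}
Let $u,u'$ be solutions with $u(0)=u'(0)$, and fix $t\ge1$. Since $\|\cdot\|_L\le\|\cdot\|_3$, Proposition~\ref{prop} applies for all large $L$, with $A$ independent of $L$. The right hand side of \eqref{main} tends to $0$ as $L\to\infty$. Hence $u=u'$ on $[0,t]$. Negative times follow by time reversal.

\subsection{The periodic problem}
On $L^2(\T_\Lambda)$ the map $\mathcal N$ is Lipschitz on bounded sets and the mass is conserved, so \eqref{nls} has a global continuous flow. The Galerkin system $i\partial_tu+\partial_x^2u=\Pi_n\mathcal N(u)$ on $E_n$ is Hamiltonian, and it conserves $J_\Lambda$ and the mass. By Liouville's theorem it preserves $\rho_{\Lambda,n}$. By Gronwall's lemma, its solution with datum $\Pi_nu$ converges in $L^2(\T_\Lambda)$ to the solution of \eqref{nls} with datum $u$. The description of $\rho_{\Lambda,n}$ given in Section~\ref{s3} and dominated convergence show that $\rho_\Lambda$ is invariant.

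\subsection{The infinite volume limit}
Let $\rho_{\Lambda_j}\to\rho$ with $\Lambda_j\to\infty$, and let $u_j$ be the periodic solution whose datum has law $\rho_{\Lambda_j}$. By invariance and \eqref{tail}, all moments of $\|u_j(t)\|_3$ are bounded uniformly in $j$ and $t$. By \eqref{emb}, $e^{-it\partial_x^2}u_j(t)$ is then bounded in mean square in $H^1_{\rm loc}(\R;\Hs^{-3/2})$. Hence the laws of the $u_j$ are tight in $C(\R;\Hs^{-2})$.

After extraction and a change of probability space, we may assume by Skorokhod's theorem that $u_j\to u$ almost surely in $C(\R;\Hs^{-2})$. For every $t$, the law of $u(t)$ is $\rho$. In particular $\|u(\cdot)\|_3\in L^k_{\rm loc}$ almost surely. Moreover $Tu_j(s,z)\to Tu(s,z)$ almost surely, and the moments of these variables are bounded uniformly in $j,s,z$ by \eqref{sg}. The kernel $K$ is integrable in $z'$, locally uniformly in time. We may therefore pass to the limit, in the mean, in Duhamel's formula tested against $\varphi_z$. Doing so for a countable dense set of $(t,z)$, we find that $u$ is almost surely a solution.

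The solutions form a Borel subset of $C(\R;\Hs^{-2})$, which is invariant under translations in time and space. On this set the continuous map $u\mapsto u(0)$ is injective. By the Lusin--Souslin theorem its image $\Sigma$ is Borel and its inverse is Borel. This defines a measurable flow on $\Sigma$, which commutes with translations. The process constructed above shows that $\rho(\Sigma)=1$ and that $\Phi_t$ preserves $\rho$. \qed

\section{The cost of a local boost}\label{s7}

Fix a real function $\phi_1\in C_0^\infty(-2,2)$ with $\phi_1(x)=x$ on $[-1,1]$. For $L\ge1$ and $v\in\R$, we set
\[
\phi(x)=L\phi_1(x/L),\qquad B_{v,L}u=e^{iv\phi}u .
\]
The map $B_{v,L}$ is continuous on $\Hs^{-2}$.

\begin{prop}\label{boost}
For every Borel function $F$ with values in $[0,1]$,
\begin{equation}\label{hel}
\big|(\E\,F\circ B_{v,L})^{1/2}-(\E F)^{1/2}\big|\le C|v|\sqrt L .
\end{equation}
Consequently, for bounded Borel functions $F$ and Borel sets $E$,
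\begin{equation}\label{tv}
|\E\,F\circ B_{v,L}-\E F|\le C|v|\sqrt L\,\sup|F|,\qquad \rho(B_{v,L}^{-1}E)\le2\rho(E)+Cv^2L .
\end{equation}
\end{prop}

\begin{proof}
By density in $L^1(\rho+(B_{v,L})_*\rho)$, it suffices to prove \eqref{hel} for $F$ Lipschitz on $\Hs^{-2}$. We first work on $\T_\Lambda$ with $\Lambda>4L$, and we extend $\phi$ periodically.

The operator $\phi_n=\Pi_n\phi\Pi_n$ is self-adjoint on $E_n$. So $e^{iv\phi_n}$ preserves the Lebesgue measure and the mass. Set $p(v)=\int F(e^{iv\phi_n}u)\,d\rho_{\Lambda,n}$. Changing variables, differentiating, and changing variables back, we get
\[
p'(v)=\int F(e^{iv\phi_n}u)\,Y_n(u)\,d\rho_{\Lambda,n},\qquad Y_n(u)=\frac d{dv}\Big|_{v=0}J_\Lambda(e^{iv\phi_n}u).
\]
Since $F^2\le F$, it follows that $|p'|\le\sqrt p\,\|Y_n\|_{L^2(\rho_{\Lambda,n})}$. We claim that
\begin{equation}\label{score}
\limsup_{n\to\infty}\|Y_n\|_{L^2(\rho_{\Lambda,n})}\le C\sqrt L .
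\end{equation}
We have $Y_n=Y^{\rm kin}+Y_n^{\rm pot}$, where
\[
Y^{\rm kin}=2\int_{\T_\Lambda}\phi'\,\im(\bar u\,\partial_xu)\,dx,\qquad
Y_n^{\rm pot}=2\kappa\re\int_{\T_\Lambda\times\R}|Tu|^{k-1}\overline{Tu}\;T(i\Pi_n\phi u)\,dz .
\]

The measure $\rho_{\Lambda,n}$ is invariant under $u\mapsto\bar u$, so $Y^{\rm kin}$ has mean zero. Its gradient is $-2i\Pi_n(2\partial_x(\phi'u)-\phi''u)$. By Lemma~\ref{bl} and \eqref{sg}, which also holds for $\rho_{\Lambda,n}$,
\[
\Var Y^{\rm kin}\le C\int\big(\|\phi'u\|_{L^2}^2+\|\phi''u\|_{L^2}^2\big)\,d\rho_{\Lambda,n}\le CL .
\]

By dominated convergence, the norm of $Y_n^{\rm pot}$ tends to the $L^2(\rho_\Lambda)$ norm of the same expression without $\Pi_n$, which we call $Y^{\rm pot}$. Write $\phi(x)=\phi(y)+\phi'(y)(x-y)+r_y(x)$. Then
\[
T(i\phi u)(z)=i\phi(y)Tu(z)-\phi'(y)\partial_\xi Tu(z)+i\,T(r_yu)(z).
\]
The first term does not contribute to $Y^{\rm pot}$. The second contributes a multiple of $\phi'(y)\partial_\xi|Tu|^{k+1}$, whose integral in $\xi$ vanishes. For the third, let $|y|\le\Lambda/2$ and $d(y)=(|y|-2L)_+$. We have $|r_y(x)|\le CL^{-1}|x-y|^2$, and $r_y(x)=0$ when $|x-y|\le d(y)$. So \eqref{sg} gives
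\[
\|T(r_yu)(z)\|_{L^4(\rho_\Lambda)}\le C\int|r_y(x)||\varphi(x-y)|\,dx\le CL^{-1}\la d(y)\ra^{-2}.
\]
Using \eqref{sg} once more, and $k>1$, we obtain
\[
\|Y^{\rm pot}\|_{L^2(\rho_\Lambda)}\le C\int\la\xi\ra^{-k}L^{-1}\la d(y)\ra^{-2}\,dz\le C .
\]
This proves \eqref{score}.

We integrate the differential inequality for $p$ and let $n\to\infty$. Since $e^{iv\phi_n}\Pi_nu\to e^{iv\phi}u$ in $L^2(\T_\Lambda)$, we obtain \eqref{hel} for $\rho_\Lambda$ and the periodized boost. The periodized boost agrees with $B_{v,L}$ on $|x|\le\Lambda/2$. By \eqref{sg}, the mean square of their difference in $\Hs^{-2}$ is $O(1/\Lambda)$. Letting $\Lambda=\Lambda_j\to\infty$ gives \eqref{hel}, and \eqref{tv} is an immediate consequence.
\end{proof}

\section{Proof of Theorem~\ref{thm4}}\label{s8}

We assume $\delta\ge0$. Note that $\delta<1$ by \eqref{delta}.

\subsection{Translating the future}
Let $C_1$ be a large constant, to be fixed in the next proof. For large $t$ and $|a|\le\log t$, we set
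\[
L=C_1t^2(\log t)^{-\delta},\qquad v=\frac a{2t},\qquad B=B_{v,L},\qquad h=|a|(\log t)^{-\delta/2}.
\]
Thus $|v|\sqrt L$ is a fixed multiple of $h$.

\begin{lemm}\label{shift}
There is a Borel set $\mathcal G$, depending on $t$ and $a$, with $\rho(\mathcal G)\ge1-C(h^2+t^{-1})$, such that for all $f\in\Ob$ and $0\le s\le t$,
\[
\E\Big[\mathbf 1_{\mathcal G}\,\big|f(\Phi_sBu)-f(\tau_{as/t}\Phi_su)\big|\Big]\le C_f\,t^{-1/2}.
\]
\end{lemm}

\begin{proof}
Let $\mathcal G_0$ be the set of $u\in\Sigma$ such that
\[
\int_0^t\|\Phi_su\|_L^k\,ds\le(A_0^k+1)t,\qquad \|\la x\ra^{-1}u\|_{L^2}\le L/2 .
\]
The invariance of $\rho$, \eqref{excess}, \eqref{tail} and Markov's inequality give $\rho(\mathcal G_0)\ge1-C/L$. We take $\mathcal G=\mathcal G_0\cap B^{-1}\mathcal G_0$. The bound on $\rho(\mathcal G)$ follows from \eqref{tv}.

Let $u\in\mathcal G$. We compare the solution $\Phi_sBu$ with the Galilean transform
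\[
u^v(s)=e^{i(vx-v^2s)}\tau_{as/t}\Phi_su
\]
given by \eqref{gal}. Their initial data differ by $(e^{iv\phi}-e^{ivx})u$, which vanishes on $(-L,L)$ and is bounded by $2|u|$. Since $|v|\le1$ and $|a|\le L$, we have $\|u^v(s)\|_L\le C\|\Phi_su\|_L$ on $[0,t]$. Hence Proposition~\ref{prop} applies, with a constant $A$ which does not depend on $t$, $a$ or $C_1$.

For large $t$ we have $\log t\le\ell\le3\log t$. By \eqref{delta},
\[
\ell^\beta L/t\ge C_1\,t\,(\log t)^{\frac{k-1}{k+1}},\qquad\text{and also}\qquad L^{2/3}\ge t^{5/4}.
\]
We fix $C_1$ so large that the right hand side of \eqref{main} is at most $e^{-t}$ for large $t$. When $t$ is large, the finitely many points which define $f$ lie in the region where \eqref{main} holds. Therefore, on $\mathcal G$,
\[
|f(\Phi_sBu)-f(u^v(s))|\le C_fe^{-t}.
\]

Finally, for every function $w$, the Cauchy--Schwarz inequality gives
\[
|f(e^{i(vx-v^2s)}w)-f(w)|\le C_f(|v|+v^2t)\,\|\la x\ra^{-1}w\|_{L^2}.
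\]
We apply this to $w=\tau_{as/t}\Phi_su$, whose law is $\rho$. Since $|v|+v^2t\le Ct^{-1/2}$, we conclude by \eqref{tail}.
\end{proof}

Let $f_1,\dots,f_n\in\Ob$ and $0\le t_1,\dots,t_n\le t$. We apply \eqref{tv} to $F=\prod_if_i\circ\Phi_{t_i}$, and then Lemma~\ref{shift}. This yields
\begin{equation}\label{key}
\Big|\E\prod_{i=1}^nf_i(\Phi_{t_i}u)-\E\prod_{i=1}^nf_i(\tau_{at_i/t}\Phi_{t_i}u)\Big|\le C_{f_1,\dots,f_n}\big(h+t^{-1/2}\big).
\end{equation}
For $h\ge1$ this bound is trivial, which is why the term $h^2$ does not appear.

\subsection{Mixing}
Assume $\delta>0$. We use \eqref{key} with $n=2$, $t_1=0$ and $t_2=t$, and average over $a\in[0,a_0]$. By the invariance of $\rho$ and \eqref{space},
\[
\big|\E[g\cdot f\circ\Phi_t]-\E g\,\E f\big|\le C_{f,g}\big(a_0(\log t)^{-\delta/2}+t^{-1/2}+a_0^{-1/2}\big).
\]
The choice $a_0=(\log t)^{\delta/3}$ gives the rate in Theorem~\ref{thm4}.

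We now prove \eqref{mix} by induction on $n$, the case $n=1$ being trivial. By density, we may take $f_i\in\Ob$. Consider a sequence of $n$-tuples of times whose mutual distances tend to infinity. It suffices to prove \eqref{mix} along a subsequence. By invariance and extraction, we may assume that
\[
0=t_1<\dots<t_n=t,\qquad t_i/t\to\alpha_i\in[0,1].
\]
The sets $I_0=\{i:\alpha_i=0\}$ and $I_1=\{i:\alpha_i>0\}$ are both non empty. Fix $a_0\ge1$ and set
\[
G=\frac1{a_0}\int_0^{a_0}\prod_{i\in I_1}f_i(\tau_{\alpha_ia}\Phi_{t_i}u)\,da,\qquad \pi_1=\prod_{i\in I_1}\E f_i .
\]
We have $\E|f_i\circ\tau_b-f_i|\to0$ as $b\to0$. Also $h\to0$, uniformly in $a\in[0,a_0]$. Averaging \eqref{key} in $a$ therefore gives
\begin{equation}\label{split}
\E\prod_{i=1}^nf_i(\Phi_{t_i}u)=\E\Big[G\prod_{i\in I_0}f_i(\Phi_{t_i}u)\Big]+o(1).
\end{equation}
The induction hypothesis applies to $I_1$. Together with dominated convergence in $a$ and $a'$, it gives $\E G\to\pi_1$ and
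\[
\E G^2\longrightarrow\frac1{a_0^2}\int_0^{a_0}\!\!\int_0^{a_0}\prod_{i\in I_1}\E\big[f_i\cdot f_i\circ\tau_{\alpha_i(a-a')}\big]\,da\,da' .
\]
By \eqref{space}, the last expression tends to $\pi_1^2$ as $a_0\to\infty$. Hence in \eqref{split} we may replace $G$ by $\pi_1$, with an error whose upper limit is arbitrarily small when $a_0$ is large. The induction hypothesis for $I_0$ now gives \eqref{mix}. This proves (i).

\subsection{Weak mixing}
Assume $\delta=0$, so that $h=|a|$. We must show that every eigenfunction is constant. Let $f\in L^2(\rho)$ and $\lambda\in\R$ be such that, for each $t$, $f\circ\Phi_t=e^{i\lambda t}f$ almost surely.

Fix $a\in[0,1]$ and $\eps>0$. Choose $g\in\Ob+i\Ob$ with $\rho(|f-g|>\eps)\le\eps$. The set
\[
E_t=\big\{u:\ |g(\Phi_tu)-e^{i\lambda t}g(u)|>2\eps\big\}
\]
has measure at most $2\eps$, and so has $\tau_a^{-1}E_t$. By \eqref{tv}, $\rho(B^{-1}E_t)\le C(\eps+a^2)$.

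Next we use Lemma~\ref{shift} at $s=0$ and $s=t$. Outside a set of measure $Ca^2+o(1)$ as $t\to\infty$, we have
\[
|g(Bu)-g(u)|\le\eps,\qquad |g(\Phi_tBu)-g(\Phi_t\tau_au)|\le\eps .
\]
If in addition $Bu\notin E_t$ and $\tau_au\notin E_t$, then $|g(\tau_au)-g(u)|\le6\eps$. Letting $t\to\infty$, we obtain
\[
\rho\big(|f\circ\tau_a-f|>8\eps\big)\le C(\eps+a^2),
\]
with $C$ independent of $g$ and $\eps$. Letting $\eps\to0$, we find
\[
q(a):=\rho(f\circ\tau_a\ne f)\le Ca^2,\qquad 0\le a\le1 .
\]
The function $q$ is subadditive, because $\rho$ is translation invariant. Hence $q(a)\le nq(a/n)\le Ca^2/n$ for all large $n$, and $q$ vanishes identically. Thus $f$ is translation invariant. By \eqref{space} and the density of $\Ob$, the translations act ergodically, so $f$ is constant. This proves (ii). \qed

\end{document}
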